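\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\rr}{\mathbb R}
\newcommand{\F}{\mathcal F}

\title{Spontaneous Stochasticity of the Hard Sphere Gas in the Boltzmann--Grad Limit:\\ A Counterexample to Propagation of Chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Newtonian hard spheres in three dimensions in the Boltzmann--Grad limit, started from the grand canonical measure built on a density $f_0$. The empirical measure is known to obey a law of large numbers for as long as the Boltzmann equation has a regular solution. We show that this law fails in the class of finite mass, energy and entropy, where the equation has global solutions. There is a compactly supported $f_0\in L^p$, $p>1$, smooth away from one point in space, for which the empirical measure at arbitrarily small times stays random along a sequence of diameters tending to zero. Chaos is therefore not propagated, and the Boltzmann--Grad limit does not exist, even in law. The cause is an avalanche, in which a vanishing fraction of the particles sets a positive fraction in motion, with a probability bounded away from $0$ and $1$.
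\end{abstract}

\tableofcontents

\section{Introduction \& Results}

We consider a gas of identical hard spheres of diameter $\eps$ in $\rr^3$. The spheres move in straight lines, and when two of them touch, with centres $x,x+\eps\omega$ and velocities $v,v_\star$, the velocities become
\begin{equation}\label{eq:coll}
v'=v-((v-v_\star)\cdot\omega)\omega,\qquad v_\star'=v_\star+((v-v_\star)\cdot\omega)\omega .
\end{equation}
This defines a measure-preserving flow outside a null set of initial configurations \cite{Al}. We study exactly these dynamics, without noise or cutoff.

Fix an integrable $f_0\ge0$ on $\rr^3\times\rr^3$ and impose the Boltzmann--Grad scaling $N=\eps^{-2}$. The initial configuration $X$ is a Poisson process of intensity $Nf_0$, conditioned on the absence of overlaps. The macroscopic state is the empirical measure
\[
\mu^\eps_t=\frac1N\sum_i\delta_{(x_i(t),v_i(t))}.
\]
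We write $F^\eps_j(t)$ for the $j$-particle correlation function at time $t$, divided by $N^j$.

\subsection{The Predicted Limit}

Kinetic theory predicts that $\mu^\eps_t$ becomes deterministic as $\eps\to0$, with a density solving
\begin{equation}\tag{BE}\label{BE}
\partial_tf+v\cdot\nabla_xf=\int_{\rr^3\times\mathbb S^2}\big(f(v')f(v_\star')-f(v)f(v_\star)\big)\,((v-v_\star)\cdot\omega)_+\,dv_\star\,d\omega .
\end{equation}
Lanford \cite{La} proved this for regular data and short times. Deng, Hani and Ma \cite{DHM} proved it, for regular data, on every time interval on which the solution has a uniform Gaussian upper bound. The equation itself makes sense much more generally: DiPerna and Lions \cite{DL} constructed global solutions for all data with finite mass, second moments and entropy. It has recently been shown that solutions in this class need not be unique \cite{OA1,OA2}.

Non-uniqueness does not decide what the particles do. The spatially homogeneous equation also has many solutions, and the large deviation rate function predicted for Kac's particle system vanishes on some which gain energy. Heydecker \cite{He} showed that these are produced by $o(N)$ exceptional particles and have exponentially small probability. Kac's system thus selects one solution, and its law of large numbers survives. We ask whether the Newtonian gas likewise has a deterministic limit for all data of finite mass, energy and entropy.

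\subsection{Main Results}

The answer is negative. Fix a continuous function $\varphi:\rr^3\to[0,1]$ of the velocity, with $\varphi(v)=0$ for $v_3\le\frac18$ and $\varphi(v)=1$ for $v_3\ge\frac14$.

\begin{theorem}\label{thm}
There exists $p>1$ such that, for every $\eta>0$, there is a compactly supported $f_0\ge0$, smooth on $\{x\ne0\}$, with
\[
\|f_0\|_{L^p}\le\eta,\qquad \int_{\rr^3} f_0(x,v)\,dv\le C|x|^{-1}\big|\log|x|\big|^{2/3},
\]
and with the following property. For every $T_\star>0$ there exist $T\in(0,T_\star)$, $\alpha>0$ and sequences $\eps_k,\eps_k'\to0$ such that, for all $k$,
\begin{enumerate}[label=\roman*).]
\item $\PP\big(\langle\varphi,\mu^{\eps_k}_T\rangle\ge\frac34\alpha\big)\ge\frac1{200}$ and $\PP\big(\langle\varphi,\mu^{\eps_k}_T\rangle\le\frac12\alpha\big)\ge\frac9{10}$;
\item $\PP\big(\langle\varphi,\mu^{\eps'_k}_T\rangle\le\frac12\alpha\big)\ge\frac{999}{1000}$.
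\end{enumerate}
\end{theorem}

The density $f_0$ does not depend on $\eps$, and has finite mass, moments and entropy. A dilation of space and time turns it into a probability density. By the first item, no subsequence of $\mu^{\eps_k}_T$ has a deterministic limit. The two items together show that the law of $\mu^\eps_T$ does not converge as $\eps\to0$. We record two consequences.

\begin{corollary}[Failure of Propagation of Chaos]\label{cor:chaos}
For this $f_0$, we have $F^\eps_j(0)\to f_0^{\otimes j}$ in $L^1$ for every $j$, but
\[
\liminf_k\big\|F_2^{\eps_k}(T)-F_1^{\eps_k}(T)\otimes F_1^{\eps_k}(T)\big\|_{L^1}>0 .
\]
\end{corollary}

\begin{corollary}[No Selection by Large Deviations]\label{cor:ldp}
Suppose that a subsequence of $\mu^{\eps_k}_T$ satisfies a large deviation upper bound in the weak topology, at any speed tending to infinity, with a good rate function $\mathcal I$. Then $\mathcal I$ has at least two zeros.
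\end{corollary}

Let us describe the mechanism. The gas consists of infinitely many cold clouds which accumulate at the origin and do not meet under free transport. For a rapidly decreasing sequence of times $t_n$, there is a dense \emph{target} of radius $r_n=t_n^3$ at rest, and a dilute \emph{pulse} of the same radius which passes above it at time $t_n$ with unit speed. A particle of unit speed which enters the target starts a cascade, and this emits about $(t_n/r_n)^2$ particles of speed $r_n/t_n$. Each of these is struck by the pulse with probability about $r_n$. One fast particle is thus replaced by about $1/t_n$ fast particles, which go on to the next target. The first fast particles come from a \emph{trigger}: two clouds which slide past each other across a gap narrower than $\eps$.

We must follow this avalanche in the deterministic dynamics until it involves a positive fraction of the gas, and by then there are many recollisions. We do not attempt to describe what happens after a recollision. Instead we construct a Lyapunov functional which shows that, whatever the particles of the avalanche do among themselves, their energy grows by a factor of at most $t_n^{-1-\delta}$ at the $n$th stage. This almost matches the lower bound $t_n^{-1+\delta}$ for a branching process without recollisions. Particles can therefore be abandoned as soon as they deviate from the branching process, provided that this is polynomially rare in $t_n$.

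The rest of the paper is organised as follows. After a review of related work, Section \ref{sec:data} defines the initial data and estimates the collision rates with undisturbed particles. Section \ref{sec:lyap} constructs the Lyapunov functional. Section \ref{sec:branch} analyses the branching process and chooses $\eps_k$. Theorem \ref{thm} is proved in Section \ref{sec:proof} by coupling this process with the gas, and the corollaries are deduced in Section \ref{sec:cor}.

\subsection{Literature Review \& Discussion}

\paragraph{The Boltzmann--Grad Limit} Besides \cite{La,DHM}, the law of large numbers is known globally for a small cloud in vacuum under a Gaussian bound \cite{IP}. Theorem \ref{thm} shows that smallness in $L^p$, for $p$ close to $1$, is not a substitute for that bound. Qi \cite{Qi} treats a class of singular data for which (\ref{BE}) is well posed. In the negative direction, chaotic data which carry specially prepared correlations can lead to an evolution other than (\ref{BE}), as in \cite{BGSS1}. Our data carry no correlations apart from the hard core.

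\paragraph{Non-Uniqueness \& Large Deviations} The closest earlier works are \cite{OA1,OA2}, which construct two entropy solutions of (\ref{BE}) on the torus with the same datum. There, cold jets concentrate at a sequence of scales, and a vanishing hot seed, added to the approximating data, is amplified by branching. We use the same principle, and our distinction between dormant and active particles corresponds to their cold and hot components. Those works concern the equation alone. Here the seed is produced by the gas itself, and the geometry is designed so that the amplification can be controlled in the particle system. We use none of their results.

For Kac's model, Basile, Benedetto, Bertini and Caglioti \cite{BBBC} answered the counterexample of \cite{He} with a corrected rate function, which vanishes only on the energy-conserving solution. Corollary \ref{cor:ldp} shows that no correction with a single zero can exist for hard spheres with general data of finite entropy. For the predicted rate function of the hard sphere gas, and for bounds with regular data at short times, see \cite{Bo,BGSS3}.

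\paragraph{Spontaneous Stochasticity \& Cascades} The survival of randomness in a formally deterministic limit is known in turbulence as spontaneous stochasticity \cite{BGK}. It has been proved for a multiscale model in \cite{MR}, and \cite{BMEG} argues that molecular noise suffices to cause it. Collision cascades in a cold medium are classical in the theory of sputtering \cite{Si}; see \cite{AKR} for hard spheres. We analyse them by following a size-biased lineage, as in \cite{LPP}. The bound on clusters in Lemma \ref{lem:rates} is a simple case of the tree estimates in \cite{BGSS2}.

\paragraph{Remarks on the Scope of the Theorem} The datum is unbounded, although its spatial density exceeds the scale-invariant size $|x|^{-1}$ only by a logarithm. We say nothing about whether smooth data can develop such behaviour at a later time. We prove randomness along a sequence of diameters, not for all small $\eps$, and we do not identify the limit points as solutions of (\ref{BE}).

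\section{Initial Data \& Dormant Particles}\label{sec:data}

\subsection{Scales}

Fix a large integer $M$, which will be an absolute constant, and set
\[
Q=\lceil M^{9/2}\rceil,\qquad \beta=Q^{-1},\qquad \delta=Q^{-3},\qquad K=5Q .
\]
We then take $t_0>0$ small, depending on $M$ and $\eta$. Constants $c,C$ may depend on $M$ but on no other parameter. We write $o(1)$ for a quantity which tends to $0$ with $t_0$, uniformly in all indices. The letter $A$ is reserved for exponents which do \emph{not} depend on $M$; it may increase from line to line.

We call the integers $n\ge0$ \emph{levels}, and group them into \emph{blocks} $\{jQ,\dots,(j+1)Q-1\}$. Let $t_{n+1}=t_n^{1+\beta}$ if $n$ and $n+1$ lie in the same block, and $t_{n+1}=t_n^M$ otherwise. Put
\[
r_n=t_n^3,\quad u_n=r_n^{11},\quad \tau_n=(\log(1/t_n))^{2/3},\quad W_n=t_n^{3-\beta},\quad w_n=\tfrac1{10}t_n^\beta,\quad T_n=2t_n .
\]
\emph{Period} $n$ is the interval $(T_{n+1},T_n]$, so that $n$ decreases as time runs. It contains the \emph{window} $J_n=[t_n-W_n,t_n+W_n]$. Finally, let
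\[
\Gamma_n=\prod_{m=0}^{n-1}t_m^{-1},\qquad G_n=\Gamma_n^{1+\delta},\qquad R_n=\Gamma_n^{2\delta},\qquad \alpha=t_0^Q .
\]
Since $(1+\beta)^Q<3$, we have $t_m\ge t_n^3$ whenever $m,n$ lie in the same block. It follows from the definitions that
\begin{equation}\label{eq:scales}
\Gamma_{n+1}\le t_n^{-2Q},\qquad \alpha/\Gamma_n\le t_{n+1}^{Q/(3M^2)},\qquad R_{n+2}^{100}\le t_n^{-\beta/2}.
\end{equation}
For the second inequality, observe that $Q+1$ consecutive steps cross at most two block boundaries.

\subsection{The Clouds}\label{sec:clouds}

Let $0\le\theta\le1$ be smooth and radial, equal to $1$ on $B(0,\frac23)$ and supported in $B(0,1)$. Let $m_u$ be the probability density proportional to $\theta(\cdot/u)$. Let $0\le g\le1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The datum $f_0$ is the sum of the following \emph{clouds}. For each level $n$ there are a \emph{target} and a \emph{pulse}, given respectively by
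\[
\frac{\tau_n}{\pi r_n}\,\theta\Big(\frac{x-r_n(2,0,-2)}{r_n}\Big)m_{u_n}(v),\qquad
\theta\Big(\frac{x+t_ne_1-2r_ne_3}{r_n}\Big)m_{u_n}(v-e_1).
\]
For $k\ge1$, let $n_k=20kQ-1$, $D_k=r_{n_k}/1000$ and $d_k=t_{n_k}^{5Q}$. \emph{Trigger} $k$ has level $n_k$, and consists of a lower and an upper cloud,
\[
\varrho_k\,\theta\Big(\frac{x}{D_k}-(3,2,0)\Big)g\Big(-\frac{x_3}{d_k}\Big)m_{d_k^2}(v),\qquad
\varrho_k\,\theta\Big(\frac{x}{D_k}-(0,2,0)\Big)g\Big(\frac{x_3}{d_k}\Big)m_{d_k^2}(v-e_1).
\]
The number $\varrho_k\le D_k^8$ is chosen in Section \ref{sec:tune}.

Each cloud is bounded by $\rho\,m_u(v-V)$, where we call $\rho$ its density, $u$ its width and $V\in\{0,e_1\}$ its velocity. The clouds at rest lie in $\{x_3<0\}$ and the moving ones in $\{x_3>0\}$. Their supports are disjoint and accumulate only at $x=0$. For $p=1+1/(10Q)$, the $p$th power of a cloud of level $n$ has integral at most $t_n$. So $f_0$ has the regularity and integrability stated in Theorem \ref{thm}.

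Choose multiples $m(k)\le kQ$ of $Q$, with each multiple occurring infinitely often. Trigger $k$ will be tuned so that items i) and ii) hold with $T=2t_{m(k)}$ and with $t_{m(k)}^Q$ in place of $\alpha$. Restricting to $\{k:m(k)=m\}$ for large $m$ then gives the theorem. We write the argument for $m(k)=0$. In general one renumbers the levels by $n\mapsto n-m(k)$. This decreases $t_0$ and leaves finitely many clouds of negative level, which are treated in period $n$ exactly like the other clouds of level less than $n$.

We only use diameters satisfying
\begin{equation}\label{eq:epsrange}
t_{n_\star}^{2Q}\le\eps\le t_{n_\star}^{Q/8},\qquad\text{where }n_\star=n_k\text{ or }n_\star=n_k+10Q .
\end{equation}
In the $j$th block after $n_\star$, the ratio $\log t_n/\log t_{n_\star}$ lies in $[M^j,(3M)^j]$. By the choice of $Q$, we have $r_n\ge\eps^{1/10}$ up to the fourth such block, and $r_n\le\eps^{10}$ from the fifth on. The clouds of the latter levels contain no particle with probability $1-o(1)$. Conditioning on this event amounts to deleting them from $f_0$, and we do so from now on.

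Move the support of each remaining cloud with its velocity $V$. The distance between any two of these sets stays much larger than the sum of $\eps$ and the two widths, with one exception: when $n_\star=n_k$, the two clouds of trigger $k$ come within distance $2d_k\le2\eps^2$.

\subsection{Dormant Particles}

\begin{definition}
A \emph{cluster} at time $t$ is a connected component of the graph of collisions on $[0,t]$. It is \emph{dormant} if it has at most $K$ particles, all from one cloud, and a \emph{single} if it has one particle. The particles of all other clusters are \emph{active}. The filtration $\F_t$ is generated by the paths on $[0,t]$ of the particles which are active at time $t$.
\end{definition}

By conservation of energy, the velocities in a dormant cluster stay within $\sqrt K\,u$ of $V$. The cluster therefore has diameter at most $C(\eps+u)$, and stays within $Cu$ of the moving support of its cloud.

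A dormant cluster can become active in three ways. It may be \emph{absorbed}, by colliding with an active particle. Two singles from the two clouds of trigger $k$ may collide, which we call a \emph{primary collision}. Any other activation by a collision of two dormant clusters is called \emph{spontaneous}.

For an active particle at $x$ at time $t$, we say that $(v_\star,\omega)$ lies in the \emph{wake} if a sphere on the path $t'\mapsto x+\eps\omega+(t'-t)v_\star$, $0\le t'<t$, would have overlapped a particle which is active at time $t-$.

\begin{lemma}[Collision Rates]\label{lem:rates}
Consider a cloud with density $\rho$, width $u$ and velocity $V$, and let $f_t$ be its evolution under free transport. The following hold for the $(\F_t)$-intensities.
\begin{enumerate}[label=\roman*).]
\item An active particle in the state $(x,v)$ absorbs clusters of the cloud at rate at most $C\rho(|v-V|+u)$, and clusters other than singles at rate at most $C\rho^2u(|v-V|+u)$. Both rates vanish unless $x$ is within $C(\eps+u)$ of the moving support.
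\item For a target or a pulse, it absorbs singles with parameters $(v_\star,\omega)$ at rate
\[
\gamma\, f_t(x+\eps\omega,v_\star)\,((v-v_\star)\cdot\omega)_+\,dv_\star\,d\omega,\qquad 1-1_{\rm wake}-C\rho(u+\eps)\le\gamma\le1 .
\]
\item Spontaneous activations inside a single cloud have total rate at most $CNt^{K-1}$. The remaining ones occur in period $n_k$, and have total intensity at most $\eps^2$.
\item Write $f^\pm_t$ for the upper and lower clouds of trigger $k$. Primary collisions have intensity
\[
\gamma\, Nf^+_t(y,v)f^-_t(y+\eps\omega,v_\star)\,((v-v_\star)\cdot\omega)_+\,dt\,dy\,dv\,dv_\star\,d\omega,\qquad 1-1_{\rm wake}-C\varrho_k\le\gamma\le1,
\]
where the wake refers to either of the two incoming paths.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: Removing a Cluster.} The definition of the law of $X$ gives the Georgii--Nguyen--Zessin identity \cite{NZ}: for $\Phi\ge0$,
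\begin{equation}\label{eq:GNZ}
\EE\sum_{\mathfrak c\subset X,\ \#\mathfrak c=j}\Phi(\mathfrak c,X\setminus \mathfrak c)=\frac{N^j}{j!}\int\EE\big[\Phi(\mathfrak c,X)\,1(X\cup \mathfrak c\text{ has no overlap})\big]f_0^{\otimes j}(\mathfrak c)\,d\mathfrak c .
\end{equation}
If $\mathfrak c$ is a dormant cluster at time $t-$, then $\mathfrak c$ and $X\setminus\mathfrak c$ evolve separately on $[0,t)$. Deleting $\mathfrak c$ changes neither the set of active particles nor their paths, so a predictable process has the same value at $t$ for $X$ and for $X\setminus\mathfrak c$.

By (\ref{eq:GNZ}), the intensity of absorptions is therefore obtained as follows. We integrate $N^jf_0^{\otimes j}/j!$ over those $\mathfrak c$ whose own evolution is a dormant cluster which hits an active particle at time $t$. We then insert the conditional probability $\gamma\le1$ that $\mathfrak c$ has overlapped no particle of $X$ on $[0,t)$. The same applies to collisions of two dormant clusters.

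\textbf{Step 2: Upper Bounds.} Replace $\gamma$ by $1$ and the cloud by its translation-invariant majorant $\rho\,m_u(v-V)$. Let $\mathfrak n_j(t)$ be the resulting mass, per unit volume, of $j$-tuples which form one cluster at time $t$. Then $\mathfrak n_1=N\rho$. A cluster is formed by the collision of two smaller ones, which evolve separately until then. Integrating over their relative translation gives, for $j\le K$,
\[
\mathfrak n_j(t)\le C\eps^2u\sum_{0<i<j}\int_0^t\mathfrak n_i\,\mathfrak n_{j-i}\,ds,\qquad\text{whence}\qquad \mathfrak n_j(t)\le CN\rho(\rho ut)^{j-1}.
\]
Item i) follows by computing the flux through a sphere of radius $\eps$, using $N\eps^2=1$. Mergers producing more than $K$ particles have rate at most $CN\rho(\rho u)^Kt^{K-1}$ per unit volume. Since $\rho u\le1$, summing over clouds gives the first part of iii). The second part is bounded by $CN\varrho_k^3d_k^2\le\eps^2$.

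\textbf{Step 3: Lower Bounds.} For singles, the flux is exactly the expression in ii) or iv). Outside the wake, $1-\gamma$ is the conditional probability that the given straight path overlaps a dormant cluster. A second application of Steps 1 and 2 bounds this by $CN\rho(\eps^3+\eps^2u)$ for clusters of the same cloud, and by $C\varrho_k$ for those of the opposite cloud of the trigger. No other cloud is within reach.
\end{proof}

\section{A Lyapunov Functional}\label{sec:lyap}

The active particles gain energy essentially only from the pulses. A slow particle produced in a target can only meet a pulse after travelling to it, and the travel is limited by the available energy. We encode this in a weight.

Let $\mathcal K$ be the solid cone with vertex $0$, axis $(1,0,-1)$ and half-angle $\pi/6$. It contains a neighbourhood of each target, and $\operatorname{dist}(x,\mathcal K)\ge|x|/4$ when $x_3\ge0$. Put
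\[
\psi(x)=\operatorname{dist}(x,\mathcal K)^2+(|x|\wedge1)^4,\qquad \chi(t,x)=\min\big(1,\psi(x)/t^2\big).
\]
Then $\sqrt\psi$ is Lipschitz and $\chi\ge(|x|\wedge1)^4$. On period $n$, let
\[
\kappa(t)=1+\frac{t_n^2}{(r_n+|t-t_n|)^2},
\]
and define weights $a,b$ by
\begin{equation}\label{eq:ode}
-a'=L\Big(a+\frac bt\Big),\qquad -b'=L\Big(\kappa a+\frac b{\sqrt t}\Big),\qquad a(T_n)=b(T_n)=1 .
\end{equation}
Here $L=L(M)\ge2$ is a large constant, fixed in the proof of Proposition \ref{prop:lyap}.

\begin{lemma}\label{lem:weights}
On period $n$ we have $1\le a,b\le t_n^{-1-\delta}$. Moreover $a(t)\le C$ for $t\ge t_n-W_n$, and $b(t_n-W_n)\ge1/t_n$. If $\kappa$ is replaced by $1$ on $J_n$, the solution of (\ref{eq:ode}) satisfies $1\le a,b\le t_n^{\beta-1-\delta}$.
\end{lemma}

\begin{proof}
Both functions decrease in time. With integrals over period $n$,
\[
I:=1+\int\kappa\le \frac C{t_n},\qquad I':=\int\kappa(s)\,|\log(s/t_n)|\,ds\le Ct_n\log\frac1{t_n}=o(1).
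\]
The diagonal terms in (\ref{eq:ode}) have bounded integrating factors, so
\[
a(t)\le C+C\int_t^{T_n}\frac{b(s)}s\,ds,\qquad b(t)\le C+C\int_t^{T_n}\kappa(s)a(s)\,ds .
\]
On $[t_n,T_n]$, substituting the second inequality in the first gives $\sup a\le C+CI'\sup a$. Hence $a\le C$ and $b\le CI$ there. For $t<t_n$, monotonicity gives $a(t)\le C+Cb(t)\log(t_n/t)$, and then $b(t)\le CI+CI'b(t)$. Thus
\[
b(t)\le CI,\qquad a(t)\le C+CI\log_+(t_n/t),
\]
and the upper bounds follow. For the modified $\kappa$ the same proof applies with $I\le Ct_n^2/W_n=Ct_n^{\beta-1}$. Finally, $b(t_n-W_n)\ge L\int_{|s-t_n|<r_n}\kappa\,ds\ge L/(2t_n)$.
\end{proof}

Write $G(t)=G_n$ on period $n$. A \emph{family} is an adapted set $S$ of active particles, started at a stopping time, to which we add every cluster absorbed by one of its members. It is stopped if a member collides with an active particle outside $S$. With $\chi_i=\chi(t,x_i(t))$, define
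\[
\Theta_S(t)=G(t)\sum_{i\in S}\big(a(t)|v_i|^2+b(t)\chi_i\big),\qquad
H_S(t)=\int^t\sum_{i\in S}\big(|v_i|^2+\chi_i\big)ds+\sum_{i\text{ absorbed}}\chi_i ,
\]
where each term of the last sum is evaluated at the time of absorption. Collisions between members of $S$ change neither quantity. This is the only fact about those collisions which we use in this section.

\begin{proposition}\label{prop:lyap}
Let $S$ be a family.
\begin{enumerate}[label=\roman*).]
\item $\Theta_S$ and $\Theta_S+GH_S$ are supermartingales. If further particles are added to $S$ at stopping times, the same holds after subtracting the jumps caused by these additions.
\item For stopping times $t_n-W_n\le s\le s'\le T_0$, we have $\EE[\Theta_S(s')^2\mid\F_s]\le C(G_n+\Theta_S(s))^2$.
\item Suppose that a member is removed from $S$, with its partner, when it collides with pulse $n$ during $J_n$. Then, for a stopping time $s\in[T_{n+1},T_n]$,
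\[
\EE\big[\Theta_S(T_n);\ S\text{ is not stopped}\mid\F_s\big]\le t_n^\beta\, G_{n+1}\sum_{i\in S(s)}\big(|v_i|^2+\chi_i\big)(s).
\]
\end{enumerate}
The same statements hold for any process whose absorption rates obey Lemma \ref{lem:rates}i).
\end{proposition}

\begin{proof}
Work in period $n$. For a member in the state $(x,v)$, put
\[
\mathcal D=(a+b/t)|v|^2+(\kappa a+b/\sqrt t)\chi .
\]
The derivatives of $a,b$ contribute $-LG_n\mathcal D$ to the drift. We claim that all other contributions of this member are at most $CG_n\mathcal D$, with $C$ independent of $L$.

In free flight, $\dot\chi\le(C\sqrt\chi\,|v|-2\chi)_+/t\le C|v|^2/t$, and the integrand of $H_S$ is at most $\mathcal D$. The particles of an absorbed cluster lie within $C(\eps+u)\ll|x|^2$ of $x$, so their values of $\chi$ are at most $2\chi(t,x)$. We bound the product of the rate and the size of the jump, divided by $G_n$, for each kind of cloud.

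\emph{Targets.} Here $\psi=|x|^4$, $\rho\le|x|^{-3/2}$ and $u\le|x|^{11}$. The product is at most $C\rho(|v|+u)(au^2+b\chi)$. The terms containing $u$ are at most $C(a+b)(|v|^2+\chi)$. For the remaining term,
\[
\rho|v|\chi\le|v|^2/t+t\rho^2\chi^2,\qquad t\rho^2\chi\le t|x|^{-3}\big(|x|^4/t^2\big)^{3/4}=t^{-1/2}.
\]

\emph{Pulses.} The product is at most $C(1+|v|)(a+b\chi)$. In pulse $m$ we have $x_3>0$ and $|x|\ge c(r_m+|t-t_m|)$. If $m\ne n$, then $|t-t_m|\ge t/2$, so $\chi\ge c$. If $m=n$, then $\kappa\chi\ge c$. In both cases $1+|v|\le C\kappa\chi+|v|^2$, and also $\chi(1+|v|)\le2\chi+|v|^2$.

\emph{Triggers.} The product is at most $C\rho(1+|v|)(a+b)$, and $\rho\le C|x|^8\le C\chi$.

This proves the claim. At time $T_{n+1}$ the weights $Ga$, $Gb$, $G$ jump downwards, since $G_nt_n^{-1-\delta}=G_{n+1}$. Item i) follows for $L$ large.

For ii), Lemma \ref{lem:weights} gives $y=CG_n$ with $G(t)a(t)\le y$ for all $t\ge t_n-W_n$. Each upward jump of $\Theta_S$ is at most $C'(y+\Theta_S)$, with $C'$ independent of $L$. The drift of $(y+\Theta_S)^2$ is then at most $(y+\Theta_S)(C''-2L)G\sum_S\mathcal D$, which is nonpositive for $L$ large.

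For iii), the factor $\kappa$ was needed only for absorptions from pulse $n$. Hence i) holds with the modified weights of Lemma \ref{lem:weights}, which also equal $1$ at $T_n$.
\end{proof}

We write $\Theta$ and $H$ for the functionals of the set of all active particles, and count every activation as an absorption in $H$. An activation which is spontaneous or primary increases $\Theta+GH$ by at most $CG_{n+1}$ in period $n$. By Lemma \ref{lem:rates}iii) and (\ref{eq:scales}), spontaneous activations inside single clouds contribute an expected total of at most
\begin{equation}\label{eq:spont}
C\sum_nG_{n+1}NT_n^K\le CN\sum_nt_n^{2Q}=o(1)\,N\alpha .
\end{equation}

\section{The Branching Process \& Choice of Diameter}\label{sec:branch}

\subsection{Sparks \& Cascades}

Fix $k$. We now define a branching process of point particles, which depends neither on $\eps$ nor on the densities of the triggers.

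A \emph{spark} is a collision, described by its \emph{type} (time, position and incoming velocities) and by $\omega$. The \emph{primary sparks} are assigned the level $n_k+1$. Their law is proportional to
\[
\nu_k=\theta\Big(\frac{y-se_1}{D_k}-(0,2,0)\Big)\theta\Big(\frac y{D_k}-(3,2,0)\Big)m_{d_k^2}(v-e_1)m_{d_k^2}(v_\star)\,((v-v_\star)\cdot\omega)_+(-\omega_3)_+\,ds\,dy\,dv\,dv_\star\,d\omega ,
\]
where $y$ ranges over the plane $\{y_3=0\}$. The total mass $|\nu_k|$ is comparable to $D_k^3$.

Let $e$ be a spark of level $n+1$. The clouds \emph{visible} to $e$ are the targets and pulses of all levels up to the end of the block containing $n+1$, or up to $n_k$ if $e$ is primary. The \emph{cascade} of $e$ starts from two particles at the position of $e$, with the outgoing velocities (\ref{eq:coll}), and runs until time $T_n$. Particles move freely. A particle in the state $(x,v)$ collides with each visible cloud $f_t$ at rate
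\begin{equation}\label{eq:ideal}
f_t(x,v_\star)\,((v-v_\star)\cdot\omega)_+\,dv_\star\,d\omega ,
\end{equation}
and is then replaced by two particles at $x$ with velocities $v',v_\star'$.

If $n\ge1$, there is one exception. A particle which collides with pulse $n$ during $J_n$ is removed from the cascade. If its speed was at most $w_n$, this collision is a spark of level $n$, a \emph{child} of $e$. The \emph{score} $Z(e)$ is the sum of the scores of the children. If $n=0$, no particle is removed, and $Z(e)=\sum\varphi(v)$, summed over the cascade at time $T_0$.

Every spark of level $n+1$ occurs before time $t_n/100$ and within distance $r_n/100$ of the origin, and its incoming velocities are within $o(1)$ of $0$ and $e_1$. By Lemma \ref{lem:weights}, its two particles satisfy
\begin{equation}\label{eq:birth}
\Theta\le CG_{n+1}\quad\text{at the time of the spark.}
\end{equation}
Indeed, in $J_{n+1}$ we have $a\le C$ and $b\chi\le Ct_{n+1}^{-3-\delta}W_{n+1}^2\le1$, while primary sparks occur in period $n$.

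We shall use the following standard property of three dimensions. Under the measure $((v-v_\star)\cdot\omega)_+d\omega$, which has mass $\pi|v-v_\star|$, each of $v',v_\star'$ is uniformly distributed on the sphere with diameter $[v,v_\star]$.

\begin{lemma}[Moments of the Score]\label{lem:moments}
For a spark $e$ of level $n+1$ and of any type,
\[
\EE Z(e)\ge\Gamma_{n+1}/R_{n+1},\qquad \big(\EE Z(e)^2\big)^{1/2}\le\Gamma_{n+1}R_{n+1}.
\]
The upper bound also holds conditionally on $\omega$.
\end{lemma}

\begin{proof}
Let $\xi$ be the number of children if $n\ge1$, and $\xi=Z(e)$ if $n=0$. By induction and the conditional Minkowski inequality, it suffices to show that $\EE\xi\ge t_n^{-1+\delta}$ and $\|\xi\|_{L^2}\le t_n^{-1-2\delta}$.

For the upper bound, run the cascade without removing particles. Each collision with a pulse adds at least $\frac12$ to $\sum|v|^2$, and $\varphi(v)\le64|v|^2$. So $\xi\le64\,\Theta(T_n)/G_n$, and we apply Proposition \ref{prop:lyap}ii) and (\ref{eq:birth}).

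For the lower bound we drop the index $n$. Let $\ell=r/\tau$ be the mean free path near the centre $x^\circ=r(2,0,-2)$ of target $n$.

\textbf{Step 1: Entering the Target.} At most $2Q$ visible targets meet $B(0,5r)$, and each has $\tau_m\le C\tau$. A flight inside this ball, with speed in $[r/t,2]$ and duration at most $2t$, is therefore free of collisions with probability at least $e^{-C\tau}$. The slower incoming particle of $e$ leaves with a direction whose density is bounded below near $(1,0,-1)/\sqrt2$; this is true for primary sparks as well. With probability at least $e^{-C\tau}$ it has speed in $[\frac12,2]$, and its first collision occurs within $2\ell$ of $x^\circ$, before time $t/50$.

\textbf{Step 2: Slowing Down.} In the rest frame of the partner, a collision splits the kinetic energy in uniformly distributed proportions. We follow one lineage, choosing each outgoing particle with probability equal to its share. The chosen shares $U_j$ are independent, with density $2U$ on $[0,1]$. The expected number of lineages with a given property is the expectation of $\prod_jU_j^{-1}$ on the event that the chosen lineage has that property.

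Suppose first that the partners are exactly at rest and fill all of space. At each collision the speed is multiplied by $\sqrt{U_j}$, and the direction turns through the angle $\arccos\sqrt{U_j}$ with uniform azimuth. The flight lengths are independent exponential variables of mean $\ell$. Let $j_\star$ be the first collision after which the speed is at most $100r/t$. We make four observations.
\begin{itemize}
\item Since $\EE\log(1/U_j)=\frac12$ and $t/r=t^{-2}$, we have $j_\star\le10\log(1/t)=10\tau^{3/2}$ with probability $1-o(1)$.
\item The conditional mean of each direction is $\frac45$ times the previous direction. The displacement is therefore a martingale with increments $O(\ell)$ in $L^2$, up to an error $O(\ell)$. By Doob's inequality, its maximum over $10\tau^{3/2}$ steps is $O(\ell\tau^{3/4})=o(r)$ in $L^2$.
\item The expected number of flights in each dyadic range of speeds is bounded. So the time spent up to collision $j_\star$ has mean at most $C\ell t/r=o(t)$.
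\item The speed after collision $j_\star$ is at least $50r/t$ with probability $\frac{15}{16}$.
\end{itemize}

From any velocity of modulus in $[50r/t,100r/t]$, the velocity $v^\circ=(-2,0,4)r/t$ can be reached in five collisions. Three deflections of at most $\pi/3$ produce any direction and keep at least $\frac18$ of the speed, and two opposite deflections reduce the speed by any desired factor. By continuity and compactness, with probability at least $c$ the velocity after collision $j_\star+5$ is within $r/(40t)$ of $v^\circ$, and the five flights have length at most $\ell$.

On the intersection of these events the lineage stays within $o(r)$ of $x^\circ$, where the density of the target is constant. Restoring the width $u$ of the target, with the same $U_j$, changes directions, speeds and collision rates by relative amounts $O(j_\star ut/r)=o(1)$. Also $\prod_jU_j^{-1}\ge c(t/r)^2$. So the expected number of particles which are created within $o(r)$ of $x^\circ$, before time $t/40$, with velocity within $r/(20t)$ of $v^\circ$, is at least $e^{-C\tau}(t/r)^2$.

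\textbf{Step 3: Meeting the Pulse.} In free flight, such a particle is within $r/4$ of $2re_3$ during $[t-r/10,t+r/10]$, and there pulse $n$ has density $1$. By the bound at the start of Step 1, its next collision is with pulse $n$ during $J_n$ with probability at least $e^{-C\tau}r$. Its speed is at most $5r/t\le w_n$, so for $n\ge1$ the collision is a child of $e$. For $n=0$, with probability at least $c$ it produces a particle with $v_3\ge\frac14$ which has no further collision before $T_0$. In both cases
\[
\EE\xi\ge e^{-C\tau}t^2/r=e^{-C\tau}/t\ge t^{-1+\delta}.\qedhere
\]
\end{proof}

\subsection{Choice of Diameter}\label{sec:tune}

Lemma \ref{lem:moments} locates the score only up to powers of $R_{n+1}$. The following choice makes finer information unnecessary. Let $F(y)=\PP(Z(e)\ge y)$ for a primary spark of law $\nu_k/|\nu_k|$. The function $y^{1/2}F(y)$ is upper semicontinuous and vanishes at $0$ and $\infty$. Let $Y$ be a maximiser, and put
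\[
\lambda=\frac1{100F(Y)} .
\]
We start the branching process from a Poisson process of primary sparks with intensity $\lambda\nu_k/|\nu_k|$, and write $Z$ for the sum of their scores. For $1\le n\le n_k+1$, let
\[
B_n=YR_n^{20}/\Gamma_n .
\]

\begin{lemma}\label{lem:tune}
Write $\Gamma=\Gamma_{n_k+1}$ and $R=R_{n_k+1}$.
\begin{enumerate}[label=\roman*).]
\item $\Gamma R^{-9}/32\le Y\le32\Gamma R^{11}$ and $\lambda\le R^{10}$. Moreover $B_n\ge R_n^{11}/32$.
\item $\PP(Z\ge Y)\ge1-e^{-1/100}$, and $\PP(Z>y)\le\frac3{100}(Y/y)^{1/2}$ for all $y>0$.
\item With probability $1-o(1)$, there are at most $B_n$ sparks of level $n$, for every $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:moments} and the Paley--Zygmund inequality, $F(\Gamma/2R)\ge1/(4R^4)$. Hence $YF(Y)^2\ge\Gamma R^{-9}/32$. Together with $F(Y)\le\min(1,\Gamma R/Y)$, this gives the bounds on $Y$ and $\lambda$. Since $\Gamma_nR_n^{-9}$ increases with $n$, the bound on $B_n$ follows.

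The number of primary sparks with score at least $Y$ is Poisson with mean $\frac1{100}$. By maximality, $\lambda F(y)\le\frac1{100}(Y/y)^{1/2}$ for all $y$. Separating the scores larger than $y$ from the others,
\[
\PP(Z>y)\le\lambda F(y)+\frac\lambda y\int_0^yF\le\frac3{100}(Y/y)^{1/2}.
\]

Given the types of the sparks of level $n$, their scores are independent and add up to $Z$. If there are more than $B_n$ of them, Lemma \ref{lem:moments} and Chebyshev's inequality give $Z>YR_n^{19}/2$ with conditional probability at least $1-4R_n^4/B_n\ge\frac12$. By ii), there are more than $B_n$ with probability at most $R_n^{-9}$, and $\sum_{n\ge1}R_n^{-9}=o(1)$.
\end{proof}

We now complete the definition of $f_0$ by setting
\begin{equation}\label{eq:epsk}
\eps_k=(\alpha/Y)^{1/2},\qquad \varrho_k=\big(\lambda\eps_k/|\nu_k|\big)^{1/2},\qquad \eps_k'=t_{n_k+10Q}^{\,Q}.
\end{equation}
Since $t_{n_k}^{-Q/3}\le\Gamma\le t_{n_k}^{-2Q}$, Lemma \ref{lem:tune}i) shows that $\eps_k$ satisfies (\ref{eq:epsrange}) with $n_\star=n_k$. It also gives $\lambda\le1/t_{n_k}$ and $\varrho_k\le\eps_k^{1/3}\le D_k^8$, as required in Section \ref{sec:clouds}.

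\section{Proof of Theorem \ref{thm}}\label{sec:proof}

We first prove item ii). For $\eps=\eps_k'$, no two clouds can touch. There are no primary collisions, and every spontaneous activation takes place inside one cloud. Dormant particles have $\varphi=0$, so Proposition \ref{prop:lyap} and (\ref{eq:spont}) give
\[
\EE\langle\varphi,\mu^\eps_{T_0}\rangle\le64\,\EE\,\Theta(T_0)/N=o(1)\,\alpha ,
\]
and we conclude by Markov's inequality.

From now on $\eps=\eps_k$, so that $N\alpha=Y$. By Lemma \ref{lem:tune}ii), $\PP(Z\ge Y)\ge0.009$ and $\PP(Z\le Y/4)\ge0.94$. Item i) is therefore a consequence of the following.

\begin{proposition}\label{prop:couple}
The gas and the branching process can be coupled so that
\[
\PP\big(|N\langle\varphi,\mu^\eps_{T_0}\rangle-Z|>Y/4\big)=o(1).
\]
\end{proposition}

\subsection{Construction of the Coupling}

Given a marked point process of intensity $q$ and a predictable intensity $q'$, keep each point with probability $\min(1,q'/q)$, and add points at rate $(q'-q)_+$ using independent randomness. The result has intensity $q'$. Points which belong to only one of the two processes are called \emph{discrepancies}, and have intensity $|q-q'|$.

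We apply this first to the primary collisions, with positions projected to $\{x_3=0\}$, to obtain the primary sparks. A spark which is matched with a true collision becomes \emph{live}. Its \emph{family} $S_e$ starts from the two spheres of that collision, and we write $\Theta_e=\Theta_{S_e}$.

While $e$ is live, each particle of its cascade has a twin in $S_e$ with the same velocity. We construct the collisions (\ref{eq:ideal}) of the particle from the absorptions of visible singles by its twin. Children produced in this way become live in turn. Their spheres also remain members of $S_e$.

For a spark of level $n+1$, put $\sigma=t_{n+1}$, or $\sigma=t_n$ if it is primary. Let $\Lambda_e(t)$ be the integral up to time $t$ of the rates in Lemma \ref{lem:rates}ii), with $\gamma$ replaced by $1_{\rm wake}$, summed over $S_e$ and over the visible clouds. A live spark \emph{fails} at the first time, up to $T_n$, at which one of the following occurs.
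\begin{enumerate}[label=(F\arabic*)]
\item A member of $S_e$ collides with anything other than a single of a visible cloud.
\item $\Theta_e>G_nt_n^{-5/4}$, or $\#S_e>\sigma^{-40}$, or $\Lambda_e>\sigma$.
\item There is a discrepancy in its cascade, or a particle of speed greater than $w_n$ is removed from its cascade.
\end{enumerate}

When $e$ fails, all of $S_e$ is declared \emph{wild}, and the children of $e$ cease to be live. We do not count those children as failures, even if they meet one of the conditions at the same moment. If $e$ is still live at time $T_n$ and $n\ge1$, it \emph{expires}: the twins of its cascade become wild, and its children continue. Spontaneously activated particles, unmatched primary pairs, and clusters absorbed by wild particles are wild as well. Because of (F1), the wild particles form a family with additions, in the sense of Proposition \ref{prop:lyap}i).

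Cascades of sparks which are not live are continued with independent randomness. Every cascade then has the rates (\ref{eq:ideal}). Since intensities determine the law \cite{Ja}, we have constructed the branching process of Section \ref{sec:branch}. Each collision displaces a twin by at most $\eps$ from its cascade particle, so by (F2) their distance never exceeds $\eps^{1/2}$.

Let $\vartheta$ be the first time at which
\begin{enumerate}[label=(\alph*)]
\item the number of sparks of some level $n$ exceeds $B_n$; or
\item $\Theta>YR_{n+1}^{30}$ in period $n$; or
\item there is a discrepancy between primary collisions and primary sparks.
\end{enumerate}
The main estimate is the following, whose proof we postpone to Section \ref{sec:fail}.

\begin{lemma}[Failures are Rare]\label{lem:fail}
For $0\le n\le n_k$, the expected number of sparks of level $n+1$ which become live by time $\vartheta$ and later fail is at most $t_n^{1/6}B_{n+1}$. The event in (c) has probability $o(1)$.
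\end{lemma}

\subsection{Proof of Proposition \ref{prop:couple}}

At most $2B_{n+1}$ sparks of level $n+1$ become live by time $\vartheta$, and $B_{n+1}G_{n+1}\le YR_{n+1}^{21}$.

\paragraph{Step 1: The Wild Particles} We bound the expected additions to $\Theta_{\rm wild}$ up to time $\vartheta$, leaving out a possible unmatched primary pair at $\vartheta$.

Spontaneous activations add $o(Y)$, by (\ref{eq:spont}) and because $\eps^2G_{n_k+1}=o(Y)$. By Proposition \ref{prop:lyap}i), iii) and (\ref{eq:birth}), expirations of level $n+1$ add at most $Ct_n^\beta B_{n+1}G_{n+1}$. By Proposition \ref{prop:lyap}ii), the value of $\Theta_e$ when $e$ ceases to be live has second moment at most $CG_{n+1}^2$. By Lemma \ref{lem:fail} and the Cauchy--Schwarz inequality, failures of level $n+1$ thus add at most $Ct_n^{1/12}B_{n+1}G_{n+1}$. Using (\ref{eq:scales}), the total is at most
\begin{equation}\label{eq:wild}
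o(Y)+CY\sum_nR_{n+1}^{21}\big(t_n^\beta+t_n^{1/12}\big)=o(Y).
\end{equation}
By Proposition \ref{prop:lyap}i), this bounds the expectation of $\Theta_{\rm wild}$ at any stopping time up to $\vartheta$, outside the event in (c).

\paragraph{Step 2: The Time $\vartheta$} Cases (a) and (c) have probability $o(1)$, by Lemmas \ref{lem:tune} and \ref{lem:fail}. In period $n$, every active particle is wild or belongs to the family of a live spark of level $n+1$. By Step 1, (\ref{eq:birth}) and optional stopping,
\[
\EE\big[\Theta(\vartheta);\ \vartheta\text{ lies in period }n,\text{ and (c) does not occur}\big]\le CYR_{n+1}^{21}.
\]
So case (b) has probability at most $o(1)+C\sum_nR_{n+1}^{-9}$. Hence $\PP(\vartheta\le T_0)=o(1)$.

\paragraph{Step 3: Conclusion} Suppose that $\vartheta>T_0$. A spark of level $1$ which is live at $T_0$ contributes equally to $Z$ and to $N\langle\varphi,\mu^\eps_{T_0}\rangle$. Every other spark of level $1$ has failed or descends from a spark which failed. Therefore
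\[
|N\langle\varphi,\mu^\eps_{T_0}\rangle-Z|\le64\,\Theta_{\rm wild}(T_0)+\sum_{e\text{ failed}}Z(e).
\]
On $\{\vartheta>T_0\}$, the first term has expectation $o(Y)$ by (\ref{eq:wild}). By Lemmas \ref{lem:moments} and \ref{lem:fail} and the Cauchy--Schwarz inequality, the second has expectation at most
\[
C\sum_nt_n^{1/12}B_{n+1}\Gamma_{n+1}R_{n+1}=CY\sum_nt_n^{1/12}R_{n+1}^{21}=o(Y).
\]
Markov's inequality completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:fail}}\label{sec:fail}

Since we know nothing about the positions of the wild particles, we need an estimate which holds for arbitrary paths. We shall reveal the rest of the gas first, and then show that the particles of one family have positions with bounded densities.

Fix $n$, and let $\sigma$ be as above. Visible clouds have radius at least $\sigma^9$ and width at least $\sigma^{99}$, so their sum and its gradient are bounded by $\sigma^{-A}$. Clouds of level beyond the visible ones stay within $5\sigma^M$ of one of the two paths $t\mapsto0$ and $t\mapsto te_1$. Also $\eps\le\sigma^{Q/8}$. We put $\zeta=\sigma^{A_0}$, where the absolute constant $A_0\ge10$ is chosen in Step 6. No exponent $A$ below depends on $A_0$.

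\paragraph{Step 1: Direct Estimates} Before (F2) occurs, $\sum_{S_e}(|v_i|^2+\chi_i)\le t_n^{-5/4}$. Speeds are thus at most $t_n^{-5/8}\le1/\sigma$, and $|x_i|\le3t_n^{3/8}$. Since $|x|^8(1+|v|)\le2|x|^4(\chi+|v|^2)$, it follows that
\begin{equation}\label{eq:dimers}
\int\sum_{i\in S_e}|x_i|^8(1+|v_i|)\,dt\le Ct_n .
\end{equation}
In targets and pulses $\rho^2u\le C|x|^8$, and in triggers $\rho\le C|x|^8$. So (\ref{eq:dimers}) bounds the total intensity of collisions with triggers and with dormant clusters other than singles.

By Lemma \ref{lem:rates}ii), discrepancies have total intensity at most $\Lambda_e+Ct_n+\sigma^{-A}\eps^{1/2}\le Ct_n$. Removals of fast particles have total intensity at most $CW_nt_n^{-5/4}/w_n^2\le t_n$. Hence each live spark fails by (F3) with conditional probability at most $Ct_n$.

Next let $e$ be a spark which is not primary, occurring at time $s$. During $[s,s+\zeta]$ its two spheres stay at height at least $r_{n+1}/2$ until they collide. They hit a dormant particle in this interval with probability at most $C\zeta$. If they hit an active one, then the parent of $e$ fails, because $s+\zeta<T_{n+1}$, and $e$ is not counted. For such sparks we may therefore assume that there is no collision in $(s,s+\zeta]$.

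\paragraph{Step 2: The Environment \& the Test Family} Suppose first that $n<n_k$. Write $s_0=t_{n+1}-W_{n+1}$ and $r=r_{n+1}=\sigma^3$, and let $\vartheta_0\ge\vartheta$ be the time defined by (b) alone.

A live spark of level $n+1$ is a collision between a single $z$ of pulse $n+1$ and an active particle $\mathfrak p$ of speed at most $w_{n+1}$. At this speed $\mathfrak p$ moves by at most $r/5$ during $J_{n+1}$. Its previous collision, if it occurred after $s_0$, could only have been with the same pulse, and would have removed it from the cascade. So $\mathfrak p$ has been in free flight since $s_0$.

Call a particle a \emph{candidate} if at time $s_0$ it is active, with speed at most $w_{n+1}$ and height at least $r/2$. By Lemma \ref{lem:weights}, each candidate contributes at least $crG_{n+1}$ to $\Theta(s_0)$. On $\{\vartheta_0\ge s_0\}$ we thus have
\begin{equation}\label{eq:cand}
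\#\{\text{candidates}\}\le CB_{n+1}R_{n+2}^{30}/r .
\end{equation}

Apply (\ref{eq:GNZ}) to $z$, so that the gas is now $X\cup\{z\}$. The sum over sparks is then bounded by a sum over candidates $\mathfrak p$, and an integral over the \emph{initial collision} $(s,v_\star,\omega)$ against the rate of Lemma \ref{lem:rates}ii) with $\gamma=1$. For each candidate this measure has mass at most $Cr$.

The \emph{environment} is the evolution of $X$ in which $\mathfrak p$ is deleted at time $s_0$. It does not depend on the initial collision. Let $\mathcal E$ be generated by the paths on $[0,T_n]$ of all particles which become active in the environment by time $T_n$, including $\mathfrak p$ up to $s_0$. We call these the \emph{revealed paths}.

If $n=n_k$, we apply (\ref{eq:GNZ}) to both spheres of the primary collision instead. The environment is the evolution of $X$, and the initial collision is integrated against the measure in Lemma \ref{lem:rates}iv) with $\gamma=1$. Integration over $y_3$ produces the factor $\eps(-\omega_3)_++O(d_k)$. By (\ref{eq:epsk}), the projected measure is within $C\lambda(\eps/D_k+d_k/\eps)\le\lambda\eps^{1/2}$ of $\lambda\nu_k/|\nu_k|$ in total variation.

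Let $H^{\rm env}$ be the value of $H(T_n)$ in the environment. Apply Proposition \ref{prop:lyap}i) in each period, using (b) at its start, and once more from time $s_0$. Primary collisions add at most $C\lambda G_{n_k+1}\le CYR_{n_k+1}^{20}$ in expectation. For each fixed index in the list (\ref{eq:cand}), we get from (\ref{eq:scales})
\begin{equation}\label{eq:Henv}
\frac1N\,\EE\big[H^{\rm env};\ \vartheta_0\ge s_0\big]\le \frac CN\sum_{m\ge n}\frac{YR_{m+2}^{30}}{G_m}\le \frac{C\alpha R_{n+2}^{30}}{\Gamma_n}\le\sigma^{10M}.
\end{equation}
For $n=n_k$, one application from time $0$ gives $\EE H^{\rm env}\le CYR_{n+1}^{20}/G_n\le\sigma^{-2}$. So the bound (\ref{eq:Henv}) holds in that case too, without the indicator.

The \emph{test family} starts at time $s$ from the two spheres leaving the initial collision. It collides with those particles which, in the environment, are still singles of visible clouds at time $T_n$. We stop it when a member touches any other particle of the environment, when two members collide, or when one of the first two bounds in (F2) is exceeded.

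The singles used by the test family have no influence on the environment. So, if the initial collision really takes place as a live spark $e$, then $S_e$ coincides with the test family until the latter is stopped, and the other particles follow the environment. Up to that time, the wake is generated by the revealed paths and by the paths of the test family.

Deleting a cluster which is dormant in the environment at $T_n$, and which the test family has not yet touched, changes neither $\mathcal E$ nor the past of the test family. Steps 1 and 2 of the proof of Lemma \ref{lem:rates} therefore apply. The upper bounds in items i) and ii) of that lemma hold for the test family \emph{conditionally on $\mathcal E$}, and so does Proposition \ref{prop:lyap}.

In particular, by (\ref{eq:birth}), the first bound in (F2) is exceeded with probability at most $Ct_n^{1/4-\delta}$. Each absorption adds at least $\sigma^{37}$ to the functional $H$ of the test family, whose mean is at most $Ct_n^{-1-\delta}$. So the second bound is exceeded with probability at most $\sigma$. Together with (\ref{eq:dimers}), this shows that, given the initial collision,
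\begin{equation}\label{eq:caps}
\PP\big(\text{stopped by these bounds, a trigger or a dormant non-single}\mid\mathcal E\big)\le t_n^{1/5}.
\end{equation}

In Steps 3--5 we fix the candidate and condition on $\mathcal E$. All expectations there include the integral over the initial collision.

\paragraph{Step 3: Regular Collisions} A \emph{line} is a maximal free flight of a member of the test family. We include the flight of each single before its absorption, and the two flights which end at the initial collision. A line $q$ has velocity $v_q$ and position $x_q(t)$, extended linearly to all times. There are at most $\sigma^{-A}$ lines, and collisions on $q$ have intensity at most
\begin{equation}\label{eq:dom}
\sigma^{-A}\,((v_q-v_\star)\cdot\omega)_+\,1_{|v_\star|\le2}\ ds'\,dv_\star\,d\omega .
\end{equation}
Such a collision, actual or potential, is \emph{regular} if
\begin{enumerate}[label=(R\arabic*)]
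\item it occurs at least a time $\zeta$ after the start of $q$;
\item $v_\star$ is at distance at least $\zeta^{1/2}$ from every straight line in $\rr^3$ through the velocities of two earlier lines;
\item both outgoing velocities are at distance at least $\zeta$ from $v_\star$ and from all earlier velocities;
\item $x_q(s')$ is at distance at least $\zeta^2$ from all other members.
\end{enumerate}
For the initial collision we require only (R3), and for a primary one also that both outgoing velocities have $|v_3|\ge\zeta$. We stop the test family at its first irregular collision too. Until then, the velocities of distinct lines are at least $\zeta$ apart.

Irregular collisions have total intensity at most
\begin{equation}\label{eq:irreg}
\sigma^{-A}\zeta .
\end{equation}
For (R1) and (R2) this follows directly from (\ref{eq:dom}). For (R3), the outgoing velocities are uniform on a sphere of diameter at least $\zeta^{1/2}$. For (R4), two lines are within distance $\zeta^2$ for a time at most $2\zeta$.

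We next exclude collisions between members. The two spheres leaving a collision move apart. A line created at a regular collision can touch another existing line only if its velocity lies within $C\eps/(\sigma\zeta^2)$ of a prescribed straight line in $\rr^3$. On the sphere of outgoing velocities, this set has relative measure at most $C\eps/(\sigma\zeta^{5/2})$. So the probability that two members collide is at most
\begin{equation}\label{eq:self}
\sigma^{-A}\zeta^{-3}\eps .
\end{equation}

The same quantity bounds the contribution to $\Lambda_e$ of regular potential collisions in the wake of the test family itself. To see this, fix lines $q\ne q'$ and parameters $(v_\star,\omega)$. The incoming path of a collision on $q$ at time $s'$ overlaps $q'$ only if
\[
\big|y_0+s'(v_q-v_\star)-t(v_{q'}-v_\star)\big|\le\eps\quad\text{for some }t,
\]
where $y_0$ does not depend on $s'$ or $t$. By (R2), the component of $v_q-v_\star$ orthogonal to $v_{q'}-v_\star$ has length at least $c\sigma\zeta^{3/2}$. Hence $s'$ is confined to an interval of length $C\eps/(\sigma\zeta^{3/2})$. An incoming path cannot overlap $q$ itself.

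\paragraph{Step 4: A Density Bound} We claim that, for every $t\le T_n$ and every ball $\mathcal B$ of radius $\ell\ge\eps$,
\begin{equation}\label{eq:density}
\EE\,\#\big\{\text{lines }q\text{ created at a regular collision before }t,\text{ with }x_q(t)\in\mathcal B\big\}\le\sigma^{-A}\zeta^{-4}\ell^3 .
\end{equation}
If $n<n_k$, the two lines leaving the initial collision are counted only for $t\ge s+\zeta$.

Let $q$ be created at time $s'$ by a collision on the line $q_0$. Up to an error $\eps$,
\[
x_q(t)=x_{q_0}(t)+y,\qquad y=(t-s')(v_q-v_{q_0}).
\]
Fix $v_\star$ and put $w=v_{q_0}-v_\star$. The two outgoing velocities have the same law under (\ref{eq:dom}), so we may take $y=-(t-s')(w\cdot\omega)\omega$. In polar coordinates,
\[
(w\cdot\omega)_+\,ds'\,d\omega=|y|^{-2}\,dy .
\]
The displacements $y$ of the lines created on $q_0$ thus have intensity at most $\sigma^{-A}|y|^{-2}1_{|y|\le2/\sigma}\,dy$.

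If $s'\le t-\zeta$, then $|y|\ge\zeta^2$ by (R3). Summing over $q_0$ proves (\ref{eq:density}) for these lines, including those leaving a non-primary initial collision. For the two lines leaving a primary collision, the time and horizontal position of the collision have density at most $\sigma^{-A}$, and the map from these to $x_q(t)$ has Jacobian $|v_3|\ge\zeta$. This gives the bound at all times. Every other line is created on a line $q_0$ which, by (R1), was itself created before $t-\zeta$. We apply the bound already proved to $q_0$ and to the ball $\mathcal B-y$ with doubled radius, and integrate against $\sigma^{-A}|y|^{-2}dy$ over $|y|\le2/\sigma$. This proves the claim.

\paragraph{Step 5: Contact with the Environment} Let $\mathcal O$ be the set of $(t,x)$ with $|x|\le10\sigma^M$ or $|x-te_1|\le10\sigma^M$. Divide time into intervals of length at most $\sigma^{M+1}$, and apply (\ref{eq:density}) at their right endpoints with $\ell=20\sigma^M$. This shows that a member comes within $\sigma^M$ of $\mathcal O$ with probability at most
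\begin{equation}\label{eq:deep}
\sigma^{-A}\zeta^{-4}\sigma^{2M}.
\end{equation}
Otherwise the test family meets no dormant particle of level beyond the visible ones.

Now divide each revealed path into pieces on which the clock $\int(\sigma^{-1}+|v|)\,dt$ advances by an amount in $[\eps,2\eps]$. Keep only the pieces which are not contained in $\mathcal O$. At any time in such a piece, there are two possibilities. Either the particle is active, and $\chi\ge\sigma^{4M}$. Or it is still dormant, in which case its speed is at most $2$, its cloud has a visible level, and it adds at least $\sigma^{37}$ to $H^{\rm env}$ on activation. Therefore
\begin{equation}\label{eq:pieces}
\#\{\text{pieces kept}\}\le\sigma^{-5M}H^{\rm env}/\eps .
\end{equation}

If a line touches a revealed path during a piece, then at the end of the piece its extension lies in an $\mathcal E$-measurable ball of radius $5\eps$. By (\ref{eq:density}) and $\eps^2=1/N$, the probability of touching a kept piece is at most
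\begin{equation}\label{eq:contact}
\sigma^{-A}\zeta^{-4}\sigma^{-5M}H^{\rm env}/N .
\end{equation}
For $n<n_k$ this omits contacts during $(s,s+\zeta]$. Those would be true collisions, and were dealt with in Step 1.

The quantity (\ref{eq:contact}) also bounds the expected contribution to $\Lambda_e$ of regular potential collisions in the wake of the revealed paths. Indeed, their incoming paths lie in visible clouds, and so stay away from $\mathcal O$. For fixed $(s',v_\star,\omega)$, the incoming path lies in a given ball at a given time only if $x_q(s')$ lies in a translate of that ball. By (R1) we may apply (\ref{eq:density}) at time $s'$, and then integrate against (\ref{eq:dom}).

\paragraph{Step 6: Conclusion} Choose $A_0$ so that (\ref{eq:irreg}) is at most $\sigma^{10}$. Then choose $M$ so large that (\ref{eq:self}), (\ref{eq:deep}) and the expectation of (\ref{eq:contact}) are each at most $\sigma^{10}$; the last is possible by (\ref{eq:Henv}). The mean of $\Lambda_e$, up to the time when the test family is stopped, is then at most $C\sigma^{10}$. By Markov's inequality, the event $\Lambda_e>\sigma$ contributes at most $C\sigma^9$.

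Adding (\ref{eq:caps}), each candidate accounts for an expected number of at most $Crt_n^{1/5}+C\sigma^9\le Crt_n^{1/5}$ failures by (F1) or (F2) which were not covered in Step 1. For primary sparks the corresponding number is at most $C\lambda t_n^{1/5}\le CB_{n+1}t_n^{1/5}$. By (\ref{eq:cand}), Step 1 and (\ref{eq:scales}), the expected number of failures is at most
\[
CB_{n+1}R_{n+2}^{30}t_n^{1/5}\le t_n^{1/6}B_{n+1}.
\]

It remains to consider (c), for which $\sigma=t_{n_k}$. By Lemma \ref{lem:rates}iv) and the total variation bound in Step 2, discrepancies outside the wake have total intensity at most $C\lambda\eps^{1/3}=o(1)$. The two incoming paths of a primary collision avoid $\mathcal O$, and their horizontal positions at any given time have density at most $\sigma^{-A}$. So the measure of those which lie in a given ball of radius $5\eps$ at a given time is at most $\sigma^{-A}\eps^2$. By (\ref{eq:pieces}) and $\EE H(T_{n_k})\le\sigma^{-2}$, discrepancies in the wake have expected intensity at most $\sigma^{-A-5M}\eps=o(1)$. This proves the lemma, and with it Theorem \ref{thm}. \qed

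\section{Proof of Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:chaos}]
By (\ref{eq:GNZ}), $F_j^\eps(0)$ equals $f_0^{\otimes j}$ times the probability that adding the $j$ given spheres to $X$ creates no overlap. If their centres are distinct and different from $0$, this probability is $1-O(N\eps^3)$, which tends to $1$. Dominated convergence gives the first claim.

By Theorem \ref{thm}i), the variance of $\langle\varphi,\mu^{\eps_k}_T\rangle$ is at least $c\alpha^2$. This variance equals
\[
\frac1N\int\varphi^2F_1^{\eps_k}(T)+\int(\varphi\otimes\varphi)\big(F_2^{\eps_k}(T)-F_1^{\eps_k}(T)\otimes F_1^{\eps_k}(T)\big).
\]
The first term is at most $\|f_0\|_{L^1}/N$, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ldp}]
The sets $\{\mu:\langle\varphi,\mu\rangle\ge\frac34\alpha\}$ and $\{\mu:\langle\varphi,\mu\rangle\le\frac12\alpha\}$ are closed and disjoint. Their probabilities are bounded below by Theorem \ref{thm}i), so the upper bound forces $\inf\mathcal I=0$ on each. Since $\mathcal I$ is good, both infima are attained.
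\end{proof}

\end{document}
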